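\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title[Uniform limits under one curvature inequality]{Uniform limits of metrics under one curvature inequality of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C21, 53C18, 53E20, 35J30}
\keywords{Scalar Riemannian invariants, $Q$-curvature, $C^0$ convergence, Ricci flow, Delaunay ends}

\begin{document}

\begin{abstract}
Let $I$ be any scalar Riemannian invariant of order $2k\geq4$ with nonzero linear part. We show that the sign of one coefficient of its quadratic part governs its behavior under uniform convergence of metrics. When this coefficient is positive, lower bounds on $I$ pass to the limit. If moreover $2k\geq 6$, a lower bound on $I$ forces the full curvature tensor to converge in $L^p$ for all $p<k$. On a closed manifold we prove that the $C^0$ closure of $\{I=\kappa\}$ is exactly $\{I\geq\kappa\}$ for each constant $\kappa\neq0$. Conformal covariance is not assumed; examples are the heat coefficients and the $Q$-curvatures of all orders up to the dimension. As an application we determine which metrics are limits of constant $Q$-curvature metrics with Delaunay ends.
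\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gluing constructions produce metrics of constant curvature that converge only weakly, and this raises the question of what a curvature equation or inequality retains in the limit. We answer it for uniform convergence and for a general class of curvatures of higher order. All metrics below are smooth, and the dimension is $n\geq3$.

Our model is the fourth order $Q$-curvature
\[
Q_4=-\frac{1}{2(n-1)}\Delta R+\frac{n^3-4n^2+16n-16}{8(n-1)^2(n-2)^2}R^2-\frac{2}{(n-2)^2}|\Ric|^2 .
\]
In general, a \emph{scalar invariant of order $2k$} is a linear combination $I$ of complete contractions of tensors $\nabla^{j_1}\Rm\otimes\dots\otimes\nabla^{j_d}\Rm$ with $\sum(j_l+2)=2k$. We call $d$ the \emph{degree} of the contraction. For $k\geq2$ one can always write
\begin{equation}\label{normal}
I=c\,\Delta^{k-1}R+b_0|\nabla^{k-2}R|^2+b_1|\nabla^{k-2}\Ric|^2+b_2|\nabla^{k-2}\Rm|^2+\dv V+I_3,
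\end{equation}
where $V$ is a natural vector field of degree two and the terms of $I_3$ have degree at least three. Put
\[
b=-(b_1+4b_2).
\]
The numbers $b$ and $c$ depend only on $I$; see Section \ref{sec:inv}. We call a metric $g$ on a closed manifold \emph{nondegenerate} if the linearization of $\phi\mapsto I(e^{2\phi}g)$ at $\phi=0$ is invertible.

Our starting point is the following theorem of J. H. Andrade, R. Caju, J. M. do \'O, J. Ratzkin and A. Silva Santos, in which $I=Q_4$.

\begin{theoremletter}[\cite{ACORS}]\label{thmA}
Let $(M^n,g)$ be closed and nondegenerate, with $n\geq5$ and $Q_4=n(n^2-4)/8$, and let $\Lambda\subset M$ be finite. If $n\geq8$, assume that the Weyl tensor and its derivatives up to order $[(n-8)/2]$ vanish on $\Lambda$. Then $g$ is a locally uniform limit on $M\setminus\Lambda$ of complete conformal metrics with $Q_4=n(n^2-4)/8$ and asymptotically Delaunay ends.
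\end{theoremletter}

Which metrics can be limits of this kind? For the scalar curvature, uniform limits are described by theorems of M. Gromov and J. Lohkamp.

\begin{theoremletter}[\cite{Gromov,Lohkamp}]\label{thmB}
If $g_i\to g$ locally uniformly and $R(g_i)\geq\kappa$ for a continuous function $\kappa$, then $R(g)\geq\kappa$. Conversely, on a closed manifold, if $\kappa<R(g)$ is smooth, then $g$ is a uniform limit of metrics whose scalar curvatures converge uniformly to $\kappa$.
\end{theoremletter}

R. Bamler \cite{Bamler} reproved the first statement by Ricci flow, and P. Burkhardt-Guim \cite{BG} extended it to continuous metrics. Quantitative versions are due to L. Mazurowski and X. Yao \cite{MY1} and to M.-C. Lee \cite{Lee}, and convergence in measure is studied in \cite{MY2}. These results concern curvature of second order. For $Q_4$, Y.-J. Lin and W. Yuan \cite{LY} proved local rigidity theorems in a topology that already controls the curvature tensor.

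Our main theorem holds in every order.

\begin{theorem}\label{main}
Let $I$ be a scalar invariant of order $2k\geq4$ with $c\neq0$ and $b>0$. Let $M$ be a manifold, not necessarily compact, and let $\kappa\in C^0(M)$. Suppose that metrics $g_i$ converge locally uniformly to a metric $g$ and that $I(g_i)\geq\kappa$. Then
\begin{enumerate}
\item[(i)] $I(g)\geq\kappa$;
\item[(ii)] if $k\geq3$, then $\Rm(g_i)\to\Rm(g)$ in $L^p_{\rm loc}$ for every $1\leq p<k$.
\end{enumerate}
\end{theorem}

Nothing is assumed about derivatives of the $g_i$, or about their scalar curvature. The convergence in (ii) takes place in fixed coordinates, without diffeomorphisms. Thus, from order six on, a one-sided bound on a single function makes \emph{every} closed pointwise condition on the curvature tensor pass to the limit. The examples of Section \ref{sec:approx} show that (ii) fails when $k=2$.

The inequality in (i) is the only constraint on the limit.

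\begin{theorem}\label{closure}
Let $I$ be as in Theorem \ref{main}, let $M$ be closed, and let $\kappa\neq0$ be a constant. The following are equivalent for a metric $g$ on $M$:
\begin{enumerate}
\item[(a)] $g$ is a uniform limit of metrics with $I=\kappa$;
\item[(b)] $I(g)\geq\kappa$;
\item[(c)] $g$ is a $C^{k-1}$ limit of nondegenerate metrics with $I=\kappa$.
\end{enumerate}
\end{theorem}

Taking $\kappa$ very negative, we see that every constant upper bound on $I$ holds on a dense set of metrics. Since $I$ may be replaced by $-I$, we obtain a dichotomy for all invariants with $bc\neq0$: of the two inequalities $I\geq\kappa$ and $I\leq\kappa$, one is $C^0$ closed and the other is $C^0$ dense. The sign of $b$ tells which is which, and the sign of the leading coefficient $c$ is irrelevant. We do not treat invariants with $bc=0$.

The hypotheses hold for Branson's curvatures $Q_{2k}$ with $4\leq2k\leq n$, by Lemma \ref{Qsign}. By the leading term formulas of \cite{Gilkey,BGO}, they also hold for $(-1)^{k+1}a_k$, where $a_k$ is the local heat coefficient of order $2k$ of the Laplacian. In the case of $Q_4$ we can answer the question raised above.

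\begin{corollary}\label{delaunay}
Let $(M^n,g)$ be closed with $n\geq5$, and let $\Lambda\subset M$ be finite and nonempty. Then $g$ is a locally uniform limit on $M\setminus\Lambda$ of complete metrics with $Q_4=n(n^2-4)/8$ and asymptotically Delaunay ends if and only if $Q_4(g)\geq n(n^2-4)/8$.
\end{corollary}

Neither nondegeneracy nor the Weyl tensor appears here. Unlike in Theorem \ref{thmA}, however, the approximating metrics need not be conformal to $g$.

As in \cite{Bamler}, we smooth the $g_i$ by Ricci flow and integrate against a solution of a backward heat equation. Three difficulties arise in higher order. First, $I$ satisfies no maximum principle, and the quadratic part of its evolution may be indefinite. We add a multiple of $R$ to the backward equation, and this makes the quadratic part positive after integration. Second, the terms of higher degree scale exactly like the quadratic ones. To absorb them we extract a small factor from $|g_i-g|$, multiplying by a function of the metric in the manner of W.-X. Shi \cite{Shi}. Third, the covariant derivatives of an ordinary cutoff function are not controlled, so we let the cutoff evolve as well. The converse uses transverse oscillations of high frequency, which are familiar from Burnett's conjecture in relativity (see \cite{HL}).

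Section \ref{sec:inv} contains the algebra. We construct the weight in Section \ref{sec:flow} and prove the estimates in Section \ref{sec:est}. Section \ref{sec:approx} solves the approximation problem, and Section \ref{sec:proof} assembles the proofs.

\section{Scalar invariants}\label{sec:inv}

Between invariants, $\equiv$ denotes equality modulo terms of degree at least three and divergences of natural vector fields of degree at least two.

\subsection{Normal form}
We recall the standard derivation of \eqref{normal}; compare \cite{BGO}. Covariant derivatives commute up to terms of higher degree. The Bianchi identities then reduce each contraction of degree one to a multiple of $\Delta^{k-1}R$. In degree two, derivatives can be moved between the factors modulo divergences. If a derivative is contracted with an index of a curvature factor, move it onto that factor and apply the contracted Bianchi identity. This replaces $\Rm$ by $\Ric$, or $\Ric$ by $R$. After finitely many steps derivatives are contracted only with each other, and \eqref{normal} follows. The same procedure, applied after expressing $\Delta\Rm$ through $\nabla^2\Ric$, gives
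\begin{equation}\label{relation}
|\nabla^j\Rm|^2\equiv4|\nabla^j\Ric|^2-|\nabla^jR|^2\qquad(j\geq1).
\end{equation}

Let $\delta$ be a flat metric on a torus and let $h=A\sin\langle\xi,x\rangle$, where $A$ is a constant trace-free symmetric matrix with $A\xi=0$. In the direction $h$ the linearized curvatures satisfy $\dot R=0$, $\dot{\Ric}=\frac12|\xi|^2h$ and $|\dot{\Rm}|=|\xi|^2|h|$. Hence the mean value of $I(\delta+sh)$ is
\begin{equation}\label{TT}
-\frac b8\,s^2|A|^2|\xi|^{2k}+O(s^3).
\end{equation}
This determines $b$, while the linearization of $I$ at $\delta$ determines $c$.

\subsection{The $Q$-curvatures}
For $n>2k$ one defines $Q_{2k}$ by $P_{2k}1=(\frac n2-k)Q_{2k}$, where $P_{2k}=(-\Delta)^k+\cdots$ is the GJMS operator \cite{GJMS}. The coefficients of $Q_{2k}$ are rational in $n$ and regular at $n=2k$, which defines the critical case \cite{Branson}. The next computation is close to the second variation formulas of \cite{MO,Matsumoto}.

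\begin{lemma}\label{Qsign}
If $4\leq2k\leq n$, then $Q_{2k}$ has $c\neq0$ and $b>0$.
\end{lemma}

\begin{proof}
The linearization of $\phi\mapsto Q_{2k}(e^{2\phi}\delta)$ is $(-\Delta)^k$, so $c\neq0$.

Let $n>2k$, and let $2\rho\,dt^2+2t\,dt\,d\rho+t^2g_\rho$ be the ambient metric of $\delta+sh$, with $h$ as above. Write $'=\partial_\rho$ and $\omega=\operatorname{tr}_{g_\rho}g'_\rho$. Up to the orders that we use, the Einstein equations \cite[Chapter 3]{FG} give $g_\rho=\delta+s\lambda(\rho)h+O(s^2)$, where $\lambda(0)=1$, and
\[
\rho\lambda''-\Big(\frac n2-1\Big)\lambda'+\frac12|\xi|^2\lambda=0,\qquad \omega'=-\frac12|g'_\rho|^2 .
\]
The Taylor coefficients of $\lambda$ satisfy $(j+1)(n-2-2j)\lambda_{j+1}=|\xi|^2\lambda_j$. Thus $\lambda_1,\dots,\lambda_{k-1}$ are positive, and so is the coefficient $\ell$ of $\rho^{k-2}$ in $(\lambda')^2$. Moreover $\omega=O(s^2)$, and its coefficient of $\rho^{k-1}$ is
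\[
\omega_{k-1}=-\frac{\ell}{2(k-1)}s^2|h|^2+O(s^3).
\]
With $w=k-n/2$ we have $-wQ_{2k}=(-\tilde\Delta)^kt^w$ at $t=1$, $\rho=0$, and $\tilde\Delta t^w=\frac w2\omega t^{w-2}$. Up to $O(s^3)$, the other $k-1$ Laplacians may be replaced by the flat one. This commutes with averaging in $x$ and sends $t^\gamma\rho^j$ to $j(2\gamma+n-2j)t^{\gamma-2}\rho^{j-1}$. So, up to $O(s^3)$, the mean of $Q_{2k}$ is that of $2^{k-2}((k-1)!)^2\omega_{k-1}$. By \eqref{TT}, $b>0$. The expression for $\ell$ is rational in $n$, and it is finite and positive at $n=2k$, which covers the critical case.
\end{proof}

\subsection{Evolution under Ricci flow}
Along a Ricci flow let $\Box=\partial_t-\Delta$. Recall from \cite{Hamilton} that $\Box\nabla^j\Rm$ is a sum of terms of degree two.

\begin{lemma}\label{choice}
If $c\neq0$, there is a constant $a$ such that
\[
\Box I-(a+1)RI\equiv\frac b2|\nabla^{k-1}\Rm|^2 .
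\]
\end{lemma}

\begin{proof}
We have $\Box R=2|\Ric|^2$, and $[\partial_t,\Delta]=2\langle\Ric,\nabla^2\cdot\rangle$ on functions. As $k\geq2$,
\[
\Box\Delta^{k-1}R\equiv2\langle\Ric,\nabla^2\Delta^{k-2}R\rangle\equiv-\langle\nabla R,\nabla\Delta^{k-2}R\rangle\equiv(-1)^{k-1}|\nabla^{k-1}R|^2 .
\]
Also $\Box|\nabla^{k-2}S|^2\equiv-2|\nabla^{k-1}S|^2$ for $S=R,\Ric,\Rm$, and $\Box(\dv V+I_3)\equiv0$. By \eqref{relation},
\[
\Box I\equiv\frac b2|\nabla^{k-1}\Rm|^2+\beta|\nabla^{k-1}R|^2
\]
for some constant $\beta$. Since $RI\equiv(-1)^{k-1}c|\nabla^{k-1}R|^2$, we take $a+1=(-1)^{k-1}\beta/c$.
\end{proof}

\section{The flow and the weight}\label{sec:flow}

In this section and the next we assume the hypotheses of Theorem \ref{main}.

\subsection{Ricci--DeTurck flow}
On the torus $\mathbb T=\mathbb R^n/\mathbb Z^n$, with $W=g^{jl}\Gamma_{jl}^q\partial_q$, this flow is
\begin{equation}\label{RDT}
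\partial_tg=-2\Ric+\mathcal L_Wg=g^{jl}\partial_j\partial_lg+B(g,\partial g),
\end{equation}
where $B$ is smooth in $g$ and quadratic in $\partial g$. We use the following result of H. Koch and T. Lamm \cite[Theorem 4.3]{KL}; see also \cite[Lemma 2 and its proof]{Bamler}.

\begin{theoremletter}[\cite{KL}]\label{thmC}
For each $\sigma>0$ there is $\sigma_0>0$ such that every metric on $\mathbb T$ with $|g-\delta|\leq\sigma_0$ is the initial value of a smooth solution of \eqref{RDT} on $[0,1]$ with
\begin{equation}\label{KLbound}
|g(t)-\delta|+\sqrt t\,|\partial g(t)|+t\,|\partial^2g(t)|\leq\sigma .
\end{equation}
If such initial metrics converge uniformly to another one, the solutions converge uniformly on $\mathbb T\times[0,1]$, and smoothly at each positive time.
\end{theoremletter}

The references work on $\mathbb R^n$, where periodic data give periodic solutions by uniqueness. The small constant in \eqref{KLbound} follows by interpolating their bounds $|g(t)-\delta|\leq C\sigma_0$ and $|\partial^3g(t)|\leq Ct^{-3/2}$.

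Fix $\theta\in(0,\frac12]$, and then a small $\sigma$ depending only on $n$, $I$ and $\theta$. Given $x_0\in M$, choose coordinates centered at $x_0$ with $g(x_0)=\delta$. For small $r$ take a cutoff $\zeta$ supported in $B_{4r}$ and equal to one on $B_{3r}$. For large $i$, Theorem \ref{thmC} applies to $\zeta g_i+(1-\zeta)\delta$ and to $\zeta g+(1-\zeta)\delta$. We denote the two solutions by $g(t)$ and $\bar g(t)$, suppressing the index $i$, and set
\[
h=g(t)-\bar g(t),\qquad \eps=\sup_{\mathbb T\times[0,1]}|h|.
\]
Thus $\eps\to0$ as $i\to\infty$. Norms of $h$ and of partial derivatives are Euclidean. All other norms, covariant derivatives, curvatures and volume elements refer to $g(t)$ unless we say otherwise.

We work on an interval $[0,T]$ with $T$ small, and take $i$ large depending on $T$, so that $g(T)$ is $C^{2k}$ close to $\bar g(T)$. \emph{Constants $C$ may depend on $g$, $r$, $I$ and $\theta$, but not on $i$ or $T$.} In particular the derivatives of $\bar g(t)$, and those of $g(T)$, are bounded by $C$ up to order $2k$.

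Let $D_t=\partial_t-\mathcal L_W$. Then $D_tg=-2\Ric$, and the evolution equations of Ricci flow hold with $\Box=D_t-\Delta$. On functions, $\Box=\partial_t-g^{jl}\partial_j\partial_l$.

\subsection{Auxiliary functions}
Fix a smooth $y_0:\mathbb T\to[-1,1]$ equal to $1$ on $B_r$ and to $-1$ outside $B_{2r}$. With $a$ as in Lemma \ref{choice}, solve backward on $[0,T]$
\[
(D_t+\Delta)v=-aRv,\quad v(T)=1,\qquad\qquad (D_t+\Delta)y=0,\quad y(T)=y_0 .
\]
Our weight is
\[
u=v\,y_+^m,\qquad m=2k+4 .
\]
On $\{y>0\}$ put $f_1=\log v$ and $f_2=\log y$. We write $\int$ for integration over this set at a fixed time, and $\iint$ for $\int_0^T\!\int$.

\begin{lemma}\label{weight}
For small $T$, the weight $u$ vanishes outside $B_{2r}$ and satisfies $u\geq C^{-1}t^\theta$ on $B_r$. Moreover,
\begin{equation}\label{small}
\iint u\big(1+|\nabla f_2|^{2k+2}\big)\leq C\sqrt T .
\end{equation}
\end{lemma}

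\begin{proof}
By \eqref{KLbound}, $|(D_t+\Delta)y_0|\leq Ct^{-1/2}$. The maximum principle gives $|y|\leq1$ and $|y-y_0|\leq C\sqrt T$. Next, $|\Rm|\leq C(n)\sigma/t$, and
\[
(D_t+\Delta)|\nabla y|^2=2|\nabla^2y|^2+4\Ric(\nabla y,\nabla y).
\]
So the maximum principle gives $t^{L\sigma}\leq v\leq t^{-L\sigma}$ and $|\nabla y|\leq Ct^{-L\sigma}$, with $L=L(n,a)$. We require $(2k+3)L\sigma\leq\theta$. Since $u|\nabla f_2|^{2k+2}=vy_+^2|\nabla y|^{2k+2}$, the lemma follows.
\end{proof}

A direct computation gives $(D_t+\Delta-R)u=\Theta u$, where
\[
\Theta=-(a+1)R+m(m-1)|\nabla f_2|^2+2m\langle\nabla f_1,\nabla f_2\rangle .
\]
Consequently, for a function $F$,
\begin{align}
\frac{d}{dt}\int uF&=\int u\,(\Box F+\Theta F)\label{fwd}\\
&=\int u\,\big((D_t+\Delta)F+2\langle\nabla\log u,\nabla F\rangle+\Theta F\big).\label{bwd}
\end{align}
Every expression that we integrate against $u$ is a sum of terms containing at most $2k+2$ negative powers of $y$. By the choice of $m$, all integrals are finite for each $i$, and integration by parts produces no boundary terms on $\{y=0\}$.

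\section{A priori estimates}\label{sec:est}

By a \emph{field of order $j$} we mean $\nabla^jf_1$ or $\nabla^jf_2$ with $j\geq1$, or $\nabla^{j-2}\Rm$ with $j\geq2$. Let $Z_j$ be the sum of the norms of the fields of order $j$. Note that $\nabla\log u=\nabla f_1+m\nabla f_2$. Set
\begin{align*}
D&=\iint u|\nabla^{k-1}\Rm|^2,& X&=\iint uZ_{k+1}^2,\\
Y_0&=\iint u|\Rm|^{k+1},& Y&=Y_0+\iint uZ_1^{2k+2}.
\end{align*}
Lemma \ref{choice} supplies the good term $D$. We will show that the errors are controlled by $X$ and $Y$, that $X$ is at most comparable to $D+1$, and that $Y$ is much smaller.

\subsection{Interpolation}
An \emph{error term} is a linear combination of complete contractions of three or more fields whose orders add up to $2k+2$. The next lemma is a weighted form of Hamilton's interpolation inequalities \cite[Section 12]{Hamilton}.

\begin{lemma}\label{interp}
For every $\tau>0$, every $1\leq j\leq k$ and every error term $\mathcal P$,
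\[
K_j:=\iint uZ_j^{(2k+2)/j}\leq\tau X+C_\tau Y,\qquad \Big|\iint u\mathcal P\Big|\leq\tau X+C_\tau Y .
\]
\end{lemma}

\begin{proof}
Put $K_{k+1}=X$. Let $2\leq j\leq k$ and $q=(2k+2)/j>2$. If $S$ is a field of order $j-1$, integration by parts gives
\[
\int u|\nabla S|^q\leq C\int uZ_{j-1}Z_j^{q-2}(Z_{j+1}+Z_1Z_j).
\]
Every field of order $j$ has the form $\nabla S$, except $\Rm$, which contributes $Y_0$. Young's inequality therefore yields
\[
K_j\leq\tau K_{j+1}+C_\tau(K_{j-1}+Y).
\]
Since $K_1\leq Y$, induction on $j$ and absorption give $K_j\leq\tau K_{j+1}+C_\tau Y$ for every $\tau$. This proves the first inequality.

If a factor in $\mathcal P$ has order greater than $k+1$, integrate by parts until its order is $k+1$. The number of factors does not decrease. So we may assume that each monomial has at most one factor of order $k+1$, all others having order at most $k$. By Young's inequality its integral is at most $\tau X+C_\tau\sum_{j\leq k}K_j$, and the first inequality finishes the proof.
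\end{proof}

\subsection{Derivatives of the weight}

\begin{lemma}\label{derivs}
We have $Y\leq C(Y_0+\sqrt T)$ and $X\leq C(D+Y+1)$.
\end{lemma}

\begin{proof}
With $a_1=a$ and $a_2=0$,
\begin{equation}\label{feq}
(D_t+\Delta)f_l=-|\nabla f_l|^2-a_lR\qquad(l=1,2).
\end{equation}
Let $z=|\nabla f_1|$, $q=z^{k-1}|\nabla^2f_1|$ and $\mu=|\nabla f_2|+|\Rm|^{1/2}$. Bochner's formula gives
\[
(D_t+\Delta+2\nabla f_1\cdot\nabla)z^2=2|\nabla^2f_1|^2+4\Ric(\nabla f_1,\nabla f_1)-2a\langle\nabla f_1,\nabla R\rangle .
\]
Apply \eqref{bwd} to $F=z^{2k}$. Discard the nonnegative term $k(k-1)z^{2k-4}|\nabla z^2|^2$, and integrate the term containing $\nabla R$ by parts. This gives
\[
\frac d{dt}\int uz^{2k}\geq2k\int uq^2-C\int u\,\mu(z+\mu)^k\big(q+(z+\mu)^{k+1}\big).
\]
On the other hand,
\[
\int uz^{2k+2}=\int y^mz^{2k}\langle\nabla f_1,\nabla v\rangle\leq C\int u\big(z^{k+1}q+\mu z^{2k+1}\big),
\]
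so $\int uz^{2k+2}\leq C\int u(q^2+\mu^{2k+2})$. By Young's inequality,
\[
\frac d{dt}\int uz^{2k}\geq C^{-1}\int uz^{2k+2}-C\int u\mu^{2k+2}.
\]
We integrate over $[0,T]$. Since $z(T)=0$, the integral of the left side is nonpositive. With \eqref{small}, this proves the first estimate.

Now differentiate \eqref{feq} $k$ times. The tensor $(D_t+\Delta)\nabla^kf_l+a_l\nabla^kR$ is a sum of contracted products of at least two fields, of total order $k+2$. Apply \eqref{bwd} to $F=|\nabla^kf_l|^2$ and integrate by parts once to get
\[
\frac d{dt}\int u|\nabla^kf_l|^2=\int u\big(2|\nabla^{k+1}f_l|^2+2a_l\langle\nabla^{k-1}R,\Delta\nabla^{k-1}f_l\rangle+\mathcal P\big),
\]
with $\mathcal P$ an error term. At time $T$ we have $\int u|\nabla^kf_l|^2\leq C$. Hence
\[
\iint u|\nabla^{k+1}f_l|^2\leq C+CD+\tau X+C_\tau Y .
\]
Summing over $l$ and taking $\tau$ small proves the second estimate.
\end{proof}

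\subsection{Nonlinear analysis}
Here we use that $\eps$ is small. Subtracting the equations \eqref{RDT} for $g(t)$ and $\bar g(t)$ gives, componentwise, $|\Box h|\leq C(|h|+|\partial h|+|\partial h|^2)$. For large $i$ it follows that
\[
\Box|h|^2\leq-|\partial h|^2+C\eps^2 .
\]
For $2\leq p\leq k$ set
\[
N=(1+|\Rm|^2)^{1/2},\qquad e_p=N^{p-2}|\nabla\Rm|^2+N^{p+1},\qquad F_p=(|h|^2-\eps^2)N^p .
\]
Then $-\eps^2N^p\leq F_p\leq0$ and $|\Box N^p|\leq Ce_p$. The cross term $\langle\nabla|h|^2,\nabla N^p\rangle$ is bounded by $C\eps|\partial h|N^{p-1}|\nabla\Rm|$. Therefore
\begin{equation}\label{pointwise}
\Box F_p\leq-\frac12|\partial h|^2N^p+C\eps^2e_p .
\end{equation}

\begin{lemma}\label{Ysmall}
For large $i$ we have $Y\leq C\eps(D+1)+C\sqrt T$.
\end{lemma}

\begin{proof}
Let $H=1+\iint u(e_k+Z_1^{2k+2})$. Since $e_k\leq C(N^{k+1}+|\nabla\Rm|^{(2k+2)/3})$, Lemmas \ref{weight}, \ref{interp} and \ref{derivs} give
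\[
H\leq C(X+Y+1)\leq C(D+Y+1).
\]
Insert $F_k$ in \eqref{fwd} and integrate in time. We have $F_k(0)\leq0$, $F_k(T)\geq-C\eps^2$ and $|\Theta F_k|\leq C\eps^2(N^{k+1}+Z_1^{2k+2})$. Thus \eqref{pointwise} yields $\iint u|\partial h|^2N^k\leq C\eps^2H$.

Let $S$ be the difference of the connections of $g(t)$ and $\bar g(t)$. It is a tensor with $|S|\leq C(|\partial h|+\eps)$, so
\begin{equation}\label{Sbound}
\iint u|S|^2N^k\leq C\eps^2H .
\end{equation}
As a $(1,3)$-tensor, $\Rm-\Rm(\bar g(t))$ is an antisymmetrization of $\nabla S$ plus terms quadratic in $S$. Pair this identity with $u|\Rm|^{k-1}\Rm$ and integrate by parts:
\[
Y_0\leq C\iint u\Big(|\Rm|^k+|S|^2|\Rm|^k+|S|\big(|\Rm|^{k-1}|\nabla\Rm|+Z_1|\Rm|^k\big)\Big).
\]
The first term on the right is at most $\frac12Y_0+C\sqrt T$. By \eqref{Sbound} and the Cauchy--Schwarz inequality, the others are at most $C\eps H$. Lemma \ref{derivs} now gives $Y\leq C\eps(D+Y+1)+C\sqrt T$, and we absorb $C\eps Y$.
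\end{proof}

\begin{proposition}\label{mono}
Suppose that $I(g_i)\geq\kappa_0$ on $B_{2r}$, where $\kappa_0$ is a constant. For all small $\tau$ and $T$,
\[
\frac b4\limsup_{i\to\infty}D\leq\int_{\mathbb T}(y_0)_+^m\big(I(\bar g(T))-\kappa_0\big)\,d\mathrm{vol}_{\bar g(T)}+C\tau+C_\tau\sqrt T ,
\]
where the constants may also depend on $\kappa_0$. In particular $X+Y\leq C$ for large $i$.
\end{proposition}

\begin{proof}
By Lemma \ref{choice} and the definition of $\Theta$, the function $\Box I+\Theta I$ is the sum of $\frac b2|\nabla^{k-1}\Rm|^2$, an error term, and $\dv V'$ with $V'$ of degree at least two. The identity $\int u\dv V'=-\int u\langle\nabla\log u,V'\rangle$ turns the last summand into an error term. Also $\iint u|\Theta|\leq C(Y+\sqrt T)$. So \eqref{fwd} with $F=I-\kappa_0$ and Lemma \ref{interp} give
\[
\int u(I-\kappa_0)\Big|_{t=0}^{t=T}\geq\frac b2D-\tau X-C_\tau(Y+\sqrt T).
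\]
The integral at $t=0$ is nonnegative, because $u$ vanishes outside $B_{2r}$. By Lemmas \ref{derivs} and \ref{Ysmall},
\[
\int u(I-\kappa_0)\Big|_{t=T}\geq\frac b2D-(C\tau+C_\tau\eps)(D+1)-C_\tau\sqrt T .
\]
Take $C\tau\leq b/8$ and let $i\to\infty$, so that $\eps\to0$ and $g(T)\to\bar g(T)$ smoothly. This proves the inequality. Fixing $\tau$ gives $D\leq C$ for large $i$, and the same two lemmas give $X+Y\leq C$.
\end{proof}

\section{Approximation problem}\label{sec:approx}

In this section $M$ is closed, $c\neq0$ and $b>0$. The letter $\eps$ now denotes a wavelength.

\subsection{Function spaces}
Fix $\alpha\in(0,1)$. Let $C^{-k,\alpha}$ be the H\"older--Zygmund space of order $\alpha-k$. Its elements have the local form $\sum_{|\beta|\leq k}\partial^\beta F_\beta$ with $F_\beta\in C^{0,\alpha}$, and multiplication by functions in $C^{k,\alpha}$ is bounded on it. An elliptic operator of order $2k$ with smooth coefficients that is invertible on $C^\infty(M)$ is an isomorphism $C^{k,\alpha}\to C^{-k,\alpha}$; see \cite[Chapter 13]{Taylor}. Since $L^\infty$ embeds compactly in $C^{-1,\alpha}$, we have locally
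\begin{equation}\label{compact}
F_\eps\to0\ \text{weakly* in }L^\infty\quad\Longrightarrow\quad\partial^\beta F_\eps\to0\ \text{in }C^{-k,\alpha}\ \text{ for }|\beta|<k .
\end{equation}

In a chart, $I(g)$ is a sum of monomials in derivatives of $g$, of total order $2k$, with coefficients depending smoothly on $g$. At most one factor of a monomial has order greater than $k$. Removing its excess derivatives by the Leibniz rule, we obtain
\begin{equation}\label{weak}
I(g)=\sum_{|\beta|\leq k}\partial^\beta F_\beta(g).
\end{equation}
Here $F_\beta(g)$ has total order $2k-|\beta|$ and involves only $g,\dots,\partial^kg$. For constant $\lambda>0$ it satisfies $F_\beta(\lambda g)=\lambda^{-k}F_\beta(g)$. In the variable $\partial^kg$, the term $F_0$ is at most quadratic and the others are affine. If $|\beta|=k$, the part containing $\partial^kg$ has the form $L_\beta(g)\partial^kg$.

\subsection{Approximate solutions}
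Let $g$ be a metric and let $\psi>0$ be smooth. Take finitely many coordinate balls $U_j$ and functions $\chi_j\in C_c^\infty(U_j)$ with $\sum\chi_j^2=1$. Let $\xi_j$ be a nonzero multiple of a coordinate function on $U_j$. We choose the multiples so that $|d\xi_j|\neq|d\xi_l|$ on $\operatorname{supp}\chi_j\cap\operatorname{supp}\chi_l$ whenever $j\neq l$. As $n\geq3$, there are orthonormal one-forms $\omega_j,\omega_j'$ on $U_j$ orthogonal to $d\xi_j$. Set
\[
A_j=2\chi_j\sqrt{\psi/b}\;|d\xi_j|^{-k}(\omega_j\otimes\omega_j-\omega_j'\otimes\omega_j'),\qquad g_\eps=g+\eps^k\sum_jA_j\sin(\xi_j/\eps).
\]
Then $\operatorname{tr}A_j=0$, $A_j(\nabla\xi_j,\cdot)=0$ and $\frac b8\sum|A_j|^2|d\xi_j|^{2k}=\psi$.

\begin{lemma}\label{osc}
As $\eps\to0$, the maps $\mathcal F_\eps(\phi)=I(e^{2\phi}g_\eps)$ from $C^{k,\alpha}$ to $C^{-k,\alpha}$ converge to
\[
\mathcal F(\phi)=I(e^{2\phi}g)-e^{-2k\phi}\psi ,
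\]
uniformly on bounded sets together with their first derivatives.
\end{lemma}

\begin{proof}
By \eqref{weak} these maps extend holomorphically to complex-valued $\phi$. In view of Cauchy's estimates it suffices to prove uniform convergence on bounded sets of such $\phi$.

Put $\gamma=e^{2\phi}g$, $\gamma_\eps=e^{2\phi}g_\eps$ and $O_\eps=\sum_jA_j\otimes(d\xi_j)^{\otimes k}\sin^{(k)}(\xi_j/\eps)$. With errors measured in $C^{0,\alpha}$,
\[
\partial^l\gamma_\eps=\partial^l\gamma+o(1)\quad(l<k),\qquad\partial^k\gamma_\eps=\partial^k\gamma+e^{2\phi}O_\eps+o(1).
\]
The weak limits below are uniform in $\phi$, since bounded subsets of $C^{k,\alpha}$ are precompact in $C^k$.

\medskip\noindent{\bf Case 1:} $|\beta|<k$. The terms of $F_\beta(\gamma_\eps)$ that are linear in $O_\eps$ tend weakly* to zero. So do the products of two different waves, because $d\xi_j\pm d\xi_l\neq0$. There remain the squares of the individual waves in $F_0$. Their weak limit at a point is the mean value obtained by freezing the coefficients there, which by \eqref{TT} and scaling is $-e^{-2k\phi}\psi$. By \eqref{compact}, these terms together contribute $-e^{-2k\phi}\psi+o(1)$ to $I(\gamma_\eps)-I(\gamma)$.

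\medskip\noindent{\bf Case 2:} $|\beta|=k$. Since $\gamma_\eps-\gamma=O(\eps^k)$, we have in $C^{0,\alpha}$
\[
F_\beta(\gamma_\eps)=F_\beta(\gamma)+e^{-2k\phi}L_\beta(g)O_\eps+o(1).
\]
Moving $e^{-2k\phi}$ outside $\partial^\beta$ produces only terms covered by \eqref{compact}. It remains to treat $\sum_{|\beta|=k}\partial^\beta(L_\beta(g)O_\eps)$. Its coefficient of $\eps^{-k}$ is given by the principal symbol of the linearization of $I$. For the $j$th wave this is a multiple of $A_j(\nabla\xi_j,\nabla\xi_j)-|d\xi_j|^2\operatorname{tr}A_j$, which vanishes. Each other term is $\eps^{-l}e^{\pm\sqrt{-1}\,\xi_j/\eps}$ times a fixed smooth function, with $l<k$. Its norm in $C^{-k,\alpha}$ is $O(\eps^{k-l-\alpha})=o(1)$.
\end{proof}

\subsection{Fixed point argument}

\begin{proposition}\label{dense}
Let $\kappa\neq0$ be a constant and suppose that $I(g)\geq\kappa$. Then $g$ is a $C^{k-1}$ limit of nondegenerate metrics with $I=\kappa$.
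\end{proposition}

\begin{proof}
Let $\mathcal A_g$ be the linearization of $\phi\mapsto e^{2k\phi}I(e^{2\phi}g)$ at zero. Its leading term is $-2(n-1)c\Delta^k$, so its spectrum is discrete. Replacing $g$ by $\lambda g$ multiplies both $I(g)$ and $\mathcal A_g$ by $\lambda^{-k}$. Since $\kappa\neq0$, we can choose $\lambda$ arbitrarily close to one so that, after this replacement,
\[
\psi:=I(g)-\kappa>0\qquad\text{and}\qquad2k\kappa\notin\operatorname{Spec}\mathcal A_g .
\]
For this $\psi$ we have $\mathcal F(0)=\kappa$, and $\mathcal F'(0)=\mathcal A_g-2k\kappa$ is invertible. By Lemma \ref{osc}, on any sufficiently small ball about zero the map
\[
\phi\longmapsto\phi-\mathcal F'(0)^{-1}\big(\mathcal F_\eps(\phi)-\kappa\big)
\]
is a contraction of the ball into itself once $\eps$ is small. Its fixed points satisfy $\phi_\eps\to0$ in $C^{k,\alpha}$, and $\mathcal F_\eps'(\phi_\eps)$ is invertible.

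To see that $\phi_\eps$ is smooth, multiply the equation $\mathcal F_\eps(\phi)=\kappa$ by $e^{2k\phi}$. It then expresses $\Delta_{g_\eps}^k\phi$ through $e^{2k\phi}$ and monomials in derivatives of $\phi$, of total order at most $2k$, in which each factor has order less than $2k$. If $\phi\in C^{j,\alpha}$ with $j\geq k$, the Leibniz rule shows that these terms lie in $C^{j+1-2k,\alpha}$. Hence $\phi\in C^{j+1,\alpha}$, and we iterate. The metrics $e^{2\phi_\eps}g_\eps$ have the required properties.
\end{proof}

When $k=2$, the Ricci tensors of these metrics are $\Ric(g)+\frac12\sum|d\xi_j|^2A_j\sin(\xi_j/\eps)+o(1)$, which do not converge in $L^1$. So the restriction $k\geq3$ in Theorem \ref{main}(ii) is necessary.

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $x_0\in M$ and use the construction of Section \ref{sec:flow}, with $\kappa_0=\inf_{B_{2r}}\kappa$.

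\medskip\noindent{\bf Part (i).} In Proposition \ref{mono} we have $D\geq0$. Let $T\to0$ and then $\tau\to0$ to obtain
\[
\int_{B_{2r}}(y_0)_+^m\big(I(g)-\kappa_0\big)\,d\mathrm{vol}_g\geq0 .
\]
Hence $\sup_{B_{2r}}I(g)\geq\inf_{B_{2r}}\kappa$ for all small $r$, and so $I(g)(x_0)\geq\kappa(x_0)$.

\medskip\noindent{\bf Part (ii).} We may assume that $2\leq p<k$. Put $s=(k+1)/(p+1)>1$ and choose $\theta<s-1$ at the start of the construction. We have
\[
e_p^s\leq C\big(1+|\Rm|^{k+1}+|\nabla\Rm|^{(2k+2)/3}\big).
\]
By Lemma \ref{weight}, Lemma \ref{interp} and Proposition \ref{mono}, $\int_0^T\!\int_{B_r}t^\theta e_p^s\leq C$ for large $i$. H\"older's inequality removes the factor $t^\theta$: for some $\nu>0$,
\begin{equation}\label{ep}
\int_0^T\!\!\int_{B_r}e_p\,dx\,dt\leq CT^\nu .
\end{equation}

Let $\eta\in C_c^\infty(B_r)$ satisfy $0\leq\eta\leq1$ and equal one near $x_0$. Multiply \eqref{pointwise} by $\eta^2$ and integrate by parts once with respect to $dx$. The resulting term satisfies
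\[
|\partial_j(\eta^2g^{jl})\,\partial_lF_p|\leq C\eps\big(\eta^2|\partial h|^2N^p+e_p\big).
\]
Since $F_p(0)\leq0$ and $F_p(T)\geq-C\eps^2$, absorption and \eqref{ep} give
\begin{equation}\label{hp}
\int_0^T\!\!\int_{B_r}\eta^2|\partial h|^2N^p\,dx\,dt\leq C\eps .
\end{equation}

Now let $E=\Rm(g(t))-\Rm(\bar g(t))$, regarded as an array of components with the Euclidean norm. The curvature evolves by $\partial_t\Rm=\Delta\Rm+\Rm*\Rm+\mathcal L_W\Rm$. Writing $\partial W*\Rm=\partial(W*\Rm)-W*\partial\Rm$, we find that $\partial_tE=\partial_jG^j+G^0$, where
\begin{align*}
|\partial E|+\sum_{j=1}^n|G^j|&\leq C\big(|\nabla\Rm|+(1+|\partial h|)N\big),\\
|G^0|&\leq C\big((1+|\partial h|)|\nabla\Rm|+(1+|\partial h|)^2N+N^2\big).
\end{align*}
Multiply by $\eta^2|E|^{p-2}E$, integrate by parts, and use $|E|\leq CN$ to obtain
\[
\Big|\frac d{dt}\int_{B_r}\eta^2|E|^p\,dx\Big|\leq C\int_{B_r}\big(e_p+\eta^2|\partial h|^2N^p\big)\,dx .
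\]
At time $T$, $E\to0$ uniformly as $i\to\infty$. By \eqref{ep} and \eqref{hp},
\[
\limsup_{i\to\infty}\int_{B_r}\eta^2|\Rm(g_i)-\Rm(g)|^p\,dx\leq CT^\nu .
\]
Letting $T\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
Theorem \ref{main} shows that (a) implies (b), Proposition \ref{dense} shows that (b) implies (c), and (c) clearly implies (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{delaunay}]
Let $\kappa=n(n^2-4)/8$. Necessity follows from Theorem \ref{main} on $M\setminus\Lambda$ and the continuity of $Q_4(g)$.

For sufficiency, Proposition \ref{dense} and a diagonal argument allow us to assume that $g$ is nondegenerate with $Q_4(g)=\kappa$. Fix $s>n$. In normal coordinates about each point of $\Lambda$ we have $g-\delta=O(|x|^2)$. Cutting off this difference at scale $\rho$ gives metrics $g_\rho$ that are flat near $\Lambda$ and converge to $g$ in $W^{2,s}$ as $\rho\to0$.

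By \eqref{weak}, the map $(\phi,\gamma)\mapsto Q_4(e^{2\phi}\gamma)$ is $C^1$ from a neighborhood of $(0,g)$ in $W^{2,s}\times W^{2,s}$ to $W^{-2,s}$. Its derivative in $\phi$ at $(0,g)$ is invertible. The implicit function theorem gives $\phi_\rho\to0$ in $W^{2,s}$ such that $Q_4(e^{2\phi_\rho}g_\rho)=\kappa$, with invertible linearization. The function $e^{(n-4)\phi_\rho/2}$ is a positive continuous weak solution of the semilinear Paneitz equation of $g_\rho$, so it is smooth.

The metrics $e^{2\phi_\rho}g_\rho$ are therefore nondegenerate, converge uniformly to $g$, and have vanishing Weyl tensor near $\Lambda$. Theorem \ref{thmA} applies to each of them, and another diagonal argument finishes the proof.
\end{proof}

\end{document}
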